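\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\hO}{\widehat\Omega}
\newcommand{\DC}{\ensuremath{(\mathrm D_{\CC})}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

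\title{The deformational Hodge conjecture implies\\ the Hodge conjecture for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\hrulefill
\begin{abstract}
The formal part of Grothendieck's variational Hodge conjecture is a theorem over $\overline\Q[[t]]$. We show that over $\CC[[t]]$ it already contains most of the algebraization problem. It implies the Hodge conjecture for all abelian varieties and the standard conjectures modulo numerical equivalence. It also implies the standard conjectures and the variational Hodge conjecture themselves, unless certain Hodge structures of odd weight have a two-dimensional substructure. The proof rests on Nori's connectivity theorem.

\begin{center}{\bf R\'esum\'e}\end{center}
{\bf La conjecture de Hodge déformationnelle entraîne la conjecture de Hodge pour les variétés abéliennes.}
Nous montrons que, sur $\CC[[t]]$, la partie formelle de la conjecture de Hodge variationnelle contient déjà l'essentiel du problème d'algébrisation. Elle entraîne notamment la conjecture de Hodge pour toutes les variétés abéliennes et les conjectures standard modulo l'équivalence numérique.
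\end{abstract}
\noindent\hrulefill

\section*{Version fran\c{c}aise abr\'eg\'ee}
Soit $Y$ la fibre spéciale d'un schéma projectif et lisse sur $k[[t]]$. Selon la conjecture $(\mathrm D_k)$, une classe de $K_0(Y)_\Q$ dont le caractère de Chern reste de Hodge se relève formellement, quitte à lui ajouter une classe homologiquement triviale. Cet énoncé ne réclame aucun cycle sur la fibre générique. Nous en tirons pourtant des cycles algébriques lorsque $k=\CC$ (théorème \ref{main}).

On l'applique d'abord à une hypersurface contenant une sous-variété donnée. Le théorème de Nori montre alors que toute classe algébrique de dimension $m$, sur une variété de dimension au moins $2m+2$, est divisible par la classe hyperplane parmi les classes algébriques (théorème \ref{lefschetz}). Il en résulte que le motif homologique d'une variété est somme d'un motif vérifiant les conjectures standard et de motifs numériquement nuls concentrés en trois degrés consécutifs (théorème \ref{splitting}). Un théorème d'annulation de Margulis exclut ces derniers pour suffisamment de familles de variétés abéliennes.

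\section{Introduction and statement of the main result}
Grothendieck's variational Hodge conjecture \cite[p.~103]{Grothendieck} predicts that a flat cohomology class in a smooth, projective family is algebraic on every fibre as soon as it is algebraic on one. Bloch, Esnault, and Kerz approach it in two steps: lift a $K$-theory class to all infinitesimal neighbourhoods of the fibre, and then algebraize. The first step has been carried out in mixed characteristic \cite{BEKp,AMMN}, and by Morrow \cite{Morrow} over $k[[t]]$ for $k$ algebraic over $\Q$. We show in this note that over $\CC[[t]]$ the two steps cannot be separated. If the first holds in general, then it produces the cycles that the second was meant to produce, up to one possible obstruction which we describe.

Let $k$ be a field of characteristic zero and $\cX$ a smooth, projective $k[[t]]$-scheme, with special fibre $Y$ and thickenings $Y_r=\cX\otimes k[t]/t^r$. As in \cite{Morrow}, let $F^p_{\rm flat}H^{2p}_\dR(Y/k)$ consist of the classes whose horizontal extension to $\cX$ lies in $F^p$. The {\em deformational Hodge conjecture over $k$} is the following assertion.
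\begin{itemize}
\item[$(\mathrm D_k)$] For every such $\cX$ and every $\xi\in K_0(Y)_\Q$ with $ch(\xi)\in\bigoplus_pF^p_{\rm flat}H^{2p}_\dR(Y/k)$, there exists $\hat\xi\in(\varprojlim_rK_0(Y_r))_\Q$ such that $ch(\hat\xi|_Y)=ch(\xi)$ in $H^*_\dR(Y/k)$.
\end{itemize}
Morrow's theorem gives $(\mathrm D_k)$ for $k$ algebraic over $\Q$. For general $k$, Bloch, Esnault, and Kerz \cite[Thm.~1.2]{BEK} prove it for those $\cX$ whose generic fibre has Chow--K\"unneth projectors, for example abelian schemes. They also show that the variational Hodge conjecture is equivalent to the same assertion with $K_0(\cX)$ in place of the limit \cite[App.~A]{BEK}. To reach the Hodge conjecture for abelian varieties they need a further algebraization hypothesis \cite[Question~1.5]{BEK}.

From now on a {\em variety} is smooth, connected, and projective over $\CC$. Betti cohomology has rational coefficients, and Tate twists are omitted. Call a rational Hodge structure of odd weight {\em exceptional} if it has a Hodge substructure of dimension exactly two.

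\begin{theorem}\label{main}
Assume \DC. Then:
\begin{enumerate}
\item The variational Hodge conjecture holds for abelian schemes over smooth complex bases, and the Hodge conjecture holds for all complex abelian varieties.
\item On every variety, cycles modulo numerical equivalence satisfy the hard Lefschetz theorem and the Hodge--Riemann relations. Numerical motives over $\CC$ are graded by weight and, after the usual change of signs, form a neutral Tannakian category.
\item Homological and numerical equivalence agree in codimension $q$ on a variety $X$ unless $H^{2q-1}(X)$ is exceptional. The Lefschetz standard conjecture holds for $X$ unless $H^i_{\rm prim}(X)\otimes H^{i+1}_{\rm prim}(X)$ is exceptional for some $i<\dim X$.
\item Let $\cX\to S$ be a smooth, projective family of varieties over a smooth, connected, quasi-projective base, and let $\overline\cX$ be a smooth, projective compactification of $\cX$. A flat class of degree $2p$ which is algebraic on a fibre $X_0$ is algebraic on all fibres, unless $H^{2p-1}(X_0)$ or $H^{2p+1}(\overline\cX)$ is exceptional.
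\end{enumerate}
\end{theorem}

The theorem is an implication: we do not prove \DC. The Hodge conjecture for abelian varieties was previously deduced from the full variational Hodge conjecture, or from the Lefschetz standard conjecture, by Abdulali and Andr\'e, building on work of Deligne \cite{Abdulali,Andre,DeligneAV,MilneAV}. Unconditionally it is known in dimension at most five \cite{Markman} and, since 2026, for abelian varieties of CM type \cite{CM,MilneReport}. We have not found (ii) or (iii) in the literature even with the full variational Hodge conjecture as hypothesis.

It may seem odd that (i) needs a hypothesis, since formal lifting is known for abelian schemes. The explanation is that we apply \DC\ to other families, namely to hypersurfaces of large degree. In section \ref{sec_lefschetz} this yields a Lefschetz theorem for algebraic classes which misses the hard Lefschetz theorem by one degree. In section \ref{sec_splitting} we determine how the standard conjectures could fail given that theorem. Theorem \ref{main} follows in section \ref{sec_main}.

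\section{A Lefschetz theorem for algebraic classes}\label{sec_lefschetz}
Write $A^q(X)\subseteq H^{2q}(X)$ for the space of algebraic classes on a variety $X$. Our only use of \DC\ is the following result.

\begin{theorem}\label{lefschetz}
Assume \DC. Let $X$ be a variety of dimension $d$ and $L$ an ample class. Then $L:A^{q-1}(X)\to A^q(X)$ is surjective whenever $2q\ge d+2$.
\end{theorem}

The proof exploits the fact that differentials of the residue field enter the obstruction to lifting, as observed in \cite{GG,BEK}. We control them by Nori's connectivity theorem, in its coherent form.

\begin{theorem}[{Nori \cite[\S\S2--3]{Nori}; see also \cite[\S0.1]{Otwinowska}}]\label{nori}
Let $X$ be a variety of dimension $n+1$ with an ample line bundle $\mathcal O(1)$, and let $a\gg0$. For any smooth morphism $T\to\PP H^0(X,\mathcal O(a))$, with corresponding family of hypersurfaces $\cY\subseteq X\times T$, one has
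\[H^j\big(X\times T,\ker(\Omega^i_{X\times T}\to\Omega^i_{\cY})\big)=0\qquad\text{for }j\le n\text{ and }i+j\le 2n.\]
\end{theorem}

For the next two lemmas, which are unconditional, fix $m\ge1$ and put $p=m+1$. Fix a variety $X$ of dimension $2p$, an ample class $L=c_1(\mathcal O(1))$, and a smooth, connected subvariety $B\subseteq X$ of dimension $m$. Let $a$ be large in terms of these data, and set
\[V=H^0(X,\mathcal O(a)),\qquad W=H^0(X,\mathcal I_B(a)).\]
The general member of $W$ is smooth, because $2m<\dim X$. Let $k_0=\CC(W\times V)$, let $k$ be an algebraic closure of $k_0$, and let $(f,g)\in(W\times V)(k_0)$ be the generic point. Our deformation is
\[\cX=\{f+tg=0\}\subseteq X_{k[[t]]},\qquad Y=\{f=0\}\subseteq X_k.\]
It is smooth over $k[[t]]$, and $B_k$ has codimension $p$ in $Y$.

We use de Rham cohomology relative to the subfield $\CC\subseteq k$. The group $H^*_\dR(Y/\CC)$ is the direct limit of the complex cohomology of the total spaces of the family $\{f=0\}$ over the \'etale neighbourhoods of $\Spec k\to W\times V$. A class in $H^{2p}_\dR(Y/\CC)$ will be called {\em ambient} if it is restricted from $H^{2p}_\dR(X_k/\CC)$.

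\begin{lemma}\label{ambient}
If $\hat\xi\in(\varprojlim_rK_0(Y_r))_\Q$, then $ch_p(\hat\xi|_Y)\in H^{2p}_\dR(Y/\CC)$ is ambient.
\end{lemma}
\begin{proof}
Put $R=k[[t]]$ and $K=k((t))$. Let $T\subseteq W\times V\times\mathbb A^1$ be the open set where $f+tg$ defines a smooth hypersurface, and let $\cY\subseteq X\times T$ be the resulting family. The pair $\cX\subseteq X_R$ is its pullback along the flat map $\Spec R\to T$. Let $\hO^i_\cX$ and $\hO^i_{X_R}$ be the pullbacks of the vector bundles $\Omega^i_{\cY/\CC}$ and $\Omega^i_{X\times T/\CC}$. The coordinate vector fields of $T$ act on $R$ as commuting derivations, so these sheaves form de Rham complexes.

We have $\Omega^\bullet_{Y_r/\CC}=\hO^\bullet_\cX/(t^r,t^{r-1}dt)$. The theorem on formal functions, applied to each term, gives
\[R\Gamma(\cX,\hO_\cX^{\ge p})=R\varprojlim_rR\Gamma(Y_r,\Omega_{Y_r/\CC}^{\ge p}).\]
So the compatible classes $ch_p(\hat\xi|_{Y_r})\in\HH^{2p}(Y_r,\Omega^{\ge p}_{Y_r/\CC})$ come from a class $c\in\HH^{2p}(\cX,\hO^{\ge p}_\cX)$.

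Next we pass to the generic fibre. Where $t\ne0$, the map $T\to\PP(V)$ given by $f+tg$ is smooth. Apply Theorem \ref{nori} to an affine open subset of this locus, with $n=2p-1$, and make the flat base change to $K$. If $i\ge p$ and $i+j=2p+1$, then $j\le n$ and $i+j\le2n$, since $p\ge2$. Hence the kernel of $\hO^{\ge p}_{X_K}\to\hO^{\ge p}_{\cX_K}$ has no hypercohomology in degree $2p+1$. Therefore $c|_{\cX_K}$ is the restriction of a class $c'$ on $X_K$.

Finally we specialize, forgetting the filtration. Let $\cZ$ be $\cX$ or $X_R$, with special fibre $Z$. The direct image on $\cZ$ of $\hO^\bullet_{\cZ_K}$ is the union of the complexes $t^{-j}\hO_\cZ^\bullet(\log t)$ for $j\ge0$. For $j\ge1$ the $j$-th successive quotient is $\Omega^\bullet_{Z/\CC}\oplus\frac{dt}t\wedge\Omega^\bullet_{Z/\CC}$ with differential $d-j\frac{dt}t\wedge$, which is acyclic. Setting $t=0$ and $dt/t=0$ therefore defines a map
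\[sp:\HH^*(\cZ_K,\hO^\bullet_{\cZ_K})\cong\HH^*(\cZ,\hO^\bullet_\cZ(\log t))\longrightarrow H^*_\dR(Z/\CC).\]
It commutes with restriction from $X_R$ to $\cX$, and on classes defined over $R$ it is restriction to the special fibre. Thus $ch_p(\hat\xi|_Y)=sp(c')|_Y$.
\end{proof}

When $B$ is a linear space, the next lemma is essentially contained in \cite{VoisinNori} and \cite[proof of Thm.~3]{Otwinowska}.

\begin{lemma}\label{nonambient}
The class $[B_k]\in H^{2p}_\dR(Y/\CC)$ is not ambient.
\end{lemma}
\begin{proof}
Consider a general pencil in $W$, with base locus $\Sigma\supseteq B$. The bundle $N^\vee_{B/X}(a)$ has rank $m+2$ and is generated by $W$. Two general sections of it are dependent in codimension $m+1$, hence nowhere on $B$. Together with Bertini's theorem this shows that $\Sigma$ is smooth and that all members of the pencil are smooth along it. Moreover $W$ embeds the blow-up of $X$ along $B$, so each singular member has a single ordinary double point. The corresponding vanishing cycles are nonzero. Indeed, the vanishing cycles of the complete linear system are conjugate up to sign and span the vanishing cohomology \cite[Chs.~2--3]{VoisinBook}, which is nonzero for $a\gg0$.

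Let $\sigma:\widetilde X\to X$ be the blow-up along $\Sigma$, fibred over $\PP^1$, and let $F$ be a smooth fibre. A singular fibre has the homotopy type of $F$ with a $2p$-cell attached along a homologically nontrivial sphere, so it has the same $H_{2p}$ as $F$. Also $H_{2p}(F)\cong H^{2m}(F)\cong H^{2m}(X)$. Hence every class in $H^{2p}(\widetilde X)$ supported on finitely many fibres has the form $[F]\cup\sigma^*y$ with $y\in H^{2m}(X)$.

Suppose that $[B_k]$ is ambient. Spread this relation out, take the trace down to an open subset of $W\times V$, and restrict to a general line in the direction of $W$. We find a dense open $U\subseteq\mathbb A^1$ such that $[B\times U]\in H^{2p}(\widetilde X_U)$ is restricted from $X\times U$. This class has weight $2p$, and $W_{2p}H^{2p}(X\times U)=H^{2p}(X)$. By strictness of the weight filtration it is restricted from some $x\in H^{2p}(X)$. Therefore
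\[[B\times\PP^1]=\sigma^*x+[F]\cup\sigma^*y\qquad\text{in }H^{2p}(\widetilde X).\]
Restricting to the exceptional divisor $\Sigma\times\PP^1$ and integrating over $\PP^1$ gives $-[B]=y|_\Sigma$ in $H^{2m}(\Sigma)$.

By hard Lefschetz there is a unique $y_0\in H^{2m}(X)$ with $L^2y_0=[B]$, and it does not depend on $a$. Pushing forward from $\Sigma$ gives $y=-a^{-2}y_0$. So the self-intersection of $B$ in $\Sigma$ is $a^{-2}\int_By_0$. But it is also
\[\int_Bc_m(N_{B/\Sigma})=\int_B\frac{c(N_{B/X})}{(1+aL)^2}=(-1)^m(m+1)\,a^m\int_BL^m+O(a^{m-1}).\]
These two expressions differ for large $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lefschetz}]
Put $m=d-q$, so that $d\ge2m+2$. The case $m=0$ is trivial, so let $m\ge1$. Rational $m$-cycles modulo rational equivalence are spanned by smooth subvarieties when $2m<d+2$ \cite[\S5]{KleimanSmooth}. It thus suffices to treat the class of a smooth, connected $B$. Cutting $X$ by smooth hypersurfaces containing $B$ and using the projection formula, we may assume that $d=2m+2$. We are then in the situation above.

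The class $\alpha=a^{-1}Ly_0\in H^{2p}(X)$ is a Hodge class with $aL\alpha=[B]$. The Gysin map $H^{2p}_\dR(Y/k)\to H^{2p+2}_\dR(X_k/k)$ is bijective by the weak Lefschetz theorem, so $[B_k]=\alpha|_Y$ in $H^{2p}_\dR(Y/k)$. Its horizontal extension is $\alpha|_\cX$, which lies in $F^p$.

Choose $\xi\in K_0(Y)_\Q$ whose Chern character in $CH^*(Y)_\Q$ is $[B_k]$. The field $k$ is abstractly isomorphic to $\CC$, so $(\mathrm D_k)$ holds and provides a class $\hat\xi$. The cycle $\zeta=ch_p(\hat\xi|_Y)\in CH^p(Y)_\Q$ has class $[B_k]$ in $H^{2p}_\dR(Y/k)$, and its class in $H^{2p}_\dR(Y/\CC)$ is ambient by Lemma \ref{ambient}. Both properties are preserved by $\mathrm{Gal}(k/k_0)$. After averaging, we may suppose that $\zeta$ is defined over $k_0$.

Over $X\setminus B$, the incidence scheme $\{(x,f,g):f(x)=0\}$ is a vector bundle. The localization sequence for Chow groups therefore shows that
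\[\zeta=\gamma|_Y+b[B_k]\qquad\text{with }\gamma\in CH^p(X)_\Q,\ b\in\Q.\]
The classes of $\zeta$ and $\gamma|_Y$ are ambient, so $b=0$ by Lemma \ref{nonambient}. Thus $[\gamma]|_Y=[B_k]$ in $H^{2p}_\dR(Y/k)$, and pushing forward gives $aL[\gamma]=[B]$.
\end{proof}

A device familiar from the theory of Lefschetz properties of graded algebras extends this to powers of $L$.

\begin{corollary}\label{powers}
Assume \DC. Then $L^j:A^{q-j}(X)\to A^q(X)$ is surjective for $1\le j\le2q-d-1$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{lefschetz} to $X\times\PP^{j-1}$ and $L+h$, where $h$ is the hyperplane class. Any $\beta\in A^q(X)$ can then be written as $(L+h)\sum_{i<j}\gamma_ih^i$ with each $\gamma_i$ algebraic. Comparing coefficients gives $\beta=\pm L^j\gamma_{j-1}$.
\end{proof}

\section{Splitting the motive of a variety}\label{sec_splitting}
Throughout this section we assume \DC, which enters only through Corollary \ref{powers}. The Lefschetz standard conjecture amounts to that corollary with $j=2q-d$. We now analyse the gap. As in \cite{KleimanWeil}, projectors will be obtained as polynomials in given correspondences.

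Let $X$ be a variety of dimension $d$ with an ample class $L$, and let $\langle\,,\rangle$ be the Poincar\'e pairing on $H=H^*(X)$. Algebraic classes on $X\times X$ form an algebra $\cA=\bigoplus_i\cA^i$ of operators on $H$, where $\cA^i$ raises degrees by the even integer $i$. It contains $L$ and is stable under transposition $u\mapsto u^t$. By the Lefschetz trace formula, $u\in\cA$ is numerically trivial if and only if the supertrace $\str(vu)$ vanishes for all $v\in\cA$. Such operators form a two-sided ideal. The class $u(x)$ is numerically trivial if $u$ and $x$ are algebraic and one of them is numerically trivial.

A {\em Lefschetz summand} is a subspace $N=eH$, where $e\in\cA^0$ is an idempotent with $e^t=e$ and $eL=Le$. Put $N^j=eH^{d+j}$ and $\cA_N=e\cA e$. The {\em width} of $N\ne0$ is the largest $w$ with $N^w\ne0$; thus $L^{w+1}=0$ on $N$. The spaces $N^{-w}$ and $N^{1-w}$ consist of primitive classes. By the Hodge--Riemann relations they contain no nonzero numerically trivial class, and
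\[\psi(x,y)=\langle L^wx,y\rangle\]
is, up to sign, a polarization of $N^{-w}$. We write $u^*$ for the $\psi$-adjoint of an endomorphism $u$ of this Hodge structure. It is also the adjoint for the positive definite Hodge metric.

\begin{theorem}\label{splitting}
Every Lefschetz summand is an orthogonal direct sum of Lefschetz summands $N$ of the following two types, where $w$ is the width of $N$.
\begin{itemize}
\item[\rm(I)] $N=\bigoplus_{j=0}^wL^jN^{-w}$, and the inverse of $L^w:N^{-w}\to N^w$ is given by some $\lambda\in\cA_N^{-2w}$.
\item[\rm(II)] The projector of $N$ is numerically trivial, $w\ge1$, and there is $\delta=\delta^t\in\cA_N^{2-2w}$ with $\delta L^{w-1}\delta=\delta$. The image $Q$ of $\delta$ contains $N^{-w}$, and the map
\[Q^{\oplus w}\to N,\qquad(x_0,\dots,x_{w-1})\mapsto\textstyle\sum_jL^jx_j,\]
is an isomorphism with algebraic inverse.
\end{itemize}
\end{theorem}

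On a summand of type I, the K\"unneth projectors and the inverse Lefschetz isomorphisms are among the algebraic operators $L^i\lambda L^j$. A numerically trivial class $x\in L^jN^{-w}$ vanishes, because $\lambda L^{w-j}x$ does. So the standard conjectures hold there. In type II, the motive $Q$ is cut out by the idempotent $\delta L^{w-1}$ and lives in the three degrees $-w$, $1-w$, $2-w$.

The first step is to make Corollary \ref{powers} respect numerical triviality.

\begin{lemma}\label{square}
Let $N$ be a Lefschetz summand of width $w\ge1$. Every numerically trivial class in $N^w$ is of the form $L^{w-1}\gamma$ with $\gamma\in N^{2-w}$ algebraic and numerically trivial.
\end{lemma}
\begin{proof}
The form $\langle L^{-w}\beta,\beta'\rangle$ is definite on the algebraic classes of $N^w$. So it suffices to show that a numerically trivial $\beta=L^w\alpha\in N^w$ vanishes if $\langle L^{w-1}\gamma,\alpha\rangle=0$ for all $\gamma$ as in the statement.

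By Corollary \ref{powers} on $X\times X$, we have $\beta\otimes\beta=(L\otimes1+1\otimes L)^{2w-1}\Gamma$ with $\Gamma$ algebraic. Pair this with $\alpha\otimes\alpha$. Since $L^{w+1}\alpha=0$, only two terms survive:
\[\langle\beta,\alpha\rangle^2=\binom{2w-1}{w}\big\langle\Gamma,\ \beta\otimes L^{w-1}\alpha+L^{w-1}\alpha\otimes\beta\big\rangle=\binom{2w-1}{w}\langle L^{w-1}\gamma,\alpha\rangle,\]
where $\gamma=e(\Gamma+\Gamma^t)(\beta)$. This $\gamma$ is numerically trivial because $\beta$ is. Hence $\langle\beta,\alpha\rangle=0$, and so $\beta=0$.
\end{proof}

We apply the lemma to $N\otimes N$, a Lefschetz summand of $H^*(X\times X)$ of width $2w$. Its algebraic classes are the elements of $\cA_N$, on which the ample class acts by $u\mapsto uL+Lu$. We find that for each numerically trivial $c\in\cA_N^{2w}$ there is a numerically trivial $\gamma\in\cA_N^{2-2w}$ such that
\begin{equation}\label{key}
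L^w\gamma L^{w-1}+L^{w-1}\gamma L^w=c.
\end{equation}

\begin{proof}[Proof of Theorem \ref{splitting}]
Let $N=eH\ne0$ have width $w$, and put $M=N^{-w}$. By induction on $\dim N$, it is enough to find a nonzero $e'\in\cA_N^0$ which defines a Lefschetz summand of type I or II.

Suppose first that there is a nonzero $\mu\in\cA_N^{-2w}$, as is the case if $w=0$. Then $r=\mu L^w$ is a nonzero endomorphism of $M$ and vanishes in all other degrees. Its adjoint is $r^*=\mu^tL^w$. The operator $r^*r$ is nonzero and semisimple, so the projector onto its image is a polynomial in $r^*r$ without constant term. This projector has the form $\lambda L^w$, with $\lambda=\lambda^t\in\cA_N^{-2w}$ and $\lambda L^w\lambda=\lambda$. For degree reasons $\lambda L^i\lambda=0$ when $i\ne w$. It follows that $e'=\sum_{j=0}^wL^j\lambda L^{w-j}$ is a symmetric idempotent commuting with $L$, of type I.

Now suppose that $\cA_N^{-2w}=0$. Then $eL^w$ is numerically trivial. Let $\gamma$ be a numerically trivial solution of (\ref{key}) with $c=eL^w$. Averaging with its transpose, we may assume that $\gamma^t=\gamma$. Put $u=\gamma L^{w-1}$. Equation (\ref{key}) says that $u+u^*=1$ on $M$, so the eigenvalues of $u$ on $M$ have real part $\frac12$.

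Let $\rho$ be the projector onto the part of $N$ where $u$ is invertible, along the part where $u$ is nilpotent. Write $\rho=P(u)u$ with $P$ a rational polynomial, and set $\delta=\rho P(u)\gamma$. Then $\delta$ is numerically trivial, and it is symmetric because each $u^i\gamma$ is. We have $\delta L^{w-1}=\rho$ and $\rho\delta=\delta$, and $Q=\delta N=\rho N$ contains $M$. Moreover
\begin{equation}\label{relations}
\delta L^i\delta=0\quad(i\le w-2),\qquad\delta L^{w-1}\delta=\delta,\qquad L^w\delta L^w=0.
\end{equation}
Indeed, the operators in the first relation have degree at most $-2w$, and the one in the last has degree greater than $2w$.

For $0\le j\le w-1$ define $s_j:N\to Q$ by
\[s_j=\delta L^{w-1-j}-\delta L^w\delta L^{w-2-j},\]
the second term being omitted when $j=w-1$. By (\ref{relations}), for $0\le i\le w-1$ the operator $s_jL^i\delta$ equals $\delta$ if $i=j$ and vanishes otherwise. Hence
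\[e'=\sum_jL^js_j=\sum_{i+j=w-1}L^j\delta L^i-\sum_{i+j=w-2}L^j\delta L^w\delta L^i\]
is a symmetric, numerically trivial idempotent with image $\bigoplus_{j<w}L^jQ$.

Since $\rho$ is the identity on $N^{-w}$, its transpose $L^{w-1}\delta$ is the identity on $N^w$. So $L^wQ\subseteq N^w\subseteq L^{w-1}Q$, and the image of $e'$ is stable under $L$. Thus $Le'=e'Le'$, and transposing gives $e'L=Le'$. The summand $e'H$ is of type II, the required inverse being $(s_j)_j$.
\end{proof}

The next result shows that any nonzero numerically trivial class forces the existence of a very small motive.

\begin{proposition}\label{elliptic}
Let $N$ be a Lefschetz summand, and suppose that $N^i$ contains a nonzero numerically trivial class. Then the homological motive $N$ has a numerically trivial direct summand whose cohomology has dimensions $1,2,1$ in degrees $i-2,i-1,i$, and is zero elsewhere. In particular, $N^{i-1}$ is exceptional.
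\end{proposition}
\begin{proof}
We may assume that $N$ is of type II. Write $Q=M\oplus Q^0\oplus Q^+$ in increasing degrees, with $M=N^{-w}$. The components in $Q$ of the given class are numerically trivial, so they lie in $Q^+$. Hence $Q^+$ contains a nonzero algebraic class, and $L^jQ^+\subseteq N^i$ for some $j<w$. It suffices to find the required summand in $Q$.

Let $\rho=\delta L^{w-1}$ and $\cE=\rho\cA^0\rho$. All elements of $\cE$ are numerically trivial. The map $\ell=\delta L^w:M\to Q^+$ is bijective, since $L^{w-1}\ell=L^w$ and $L^{w-1}$ is injective on $Q$. For $v\in\cE$ define two endomorphisms of $M$ by
\[v_-=v|_M,\qquad v_+=\ell^{-1}v\ell.\]
The adjoint of $v$ for the perfect pairing $\langle L^{w-1}x,y\rangle$ on $Q$ is $v^\dagger=\delta v^tL^{w-1}\in\cE$. As $\psi(x,y)=\langle L^{w-1}\ell x,y\rangle$, we have $(v^\dagger)_\pm=(v_\mp)^*$.

The algebraic classes in $Q^+$ form an $\cE$-module. Choose a simple submodule and write it as $\ell M_0$. Then $M_0\subseteq M$ consists of Hodge classes and is stable under every $v_+$. Let $\pi$ be the orthogonal projector onto $M_0$, and extend each $b\in\End(M_0)$ by zero on $M_0^\perp$. The classes in $L^wM_0=L^{w-1}\ell M_0$ are algebraic, so $L^wb$ belongs to $\cA_N^{2w}$. Like every element of $\cA_N$, it is numerically trivial. Solve (\ref{key}) with $c=L^wb$, and put $v=\rho\gamma L^{w-1}\rho$. Then $L^wv_-=L^w\gamma L^{w-1}$ and $L^wv_+=L^{w-1}\gamma L^w$ on $M$. We conclude that
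\begin{equation}\label{sum}
\text{every }b\in\End(M_0)\text{ equals }v_-+v_+\text{ for some }v\in\cE.
\end{equation}

We use (\ref{sum}) twice. First, let $\cE_0\subseteq\End(M_0)$ be the algebra of all $v_+|_{M_0}$. The operators $\pi v_-\pi$ make up $\cE_0^*$, so $\End(M_0)=\cE_0+\cE_0^*$. Both algebras contain the identity, whence $\dim\cE_0>\frac12(\dim M_0)^2$. On the other hand $M_0$ is a faithful simple $\cE_0$-module. So $\cE_0=\End_\Delta(M_0)$ for a division algebra $\Delta$, and $\dim\cE_0=(\dim M_0)^2/\dim\Delta$. Therefore $\cE_0=\End(M_0)$.

Second, take $b=\pi$. Averaging with $v^\dagger$, we obtain $v$ with $v_-=v_+^*$ and $v_-+v_+=\pi$. Both $v_+$ and $v_-$ preserve $M_0$, hence also $M_0^\perp$. Their eigenvalues have real part $\frac12$ on $M_0$ and real part $0$ on $M_0^\perp$. So there is an idempotent $\varepsilon\in\Q[v]\subseteq\cE$ with $\varepsilon_+=\varepsilon_-=\pi$.

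It follows that $v\mapsto v_+$ and $v\mapsto v_-$ are surjective ring homomorphisms $\varepsilon\cE\varepsilon\to\End(M_0)$. Choose a primitive idempotent $\eta\in\varepsilon\cE\varepsilon$ with $\eta_+\ne0$. A surjection of finite-dimensional algebras sends a primitive idempotent to a primitive idempotent or to zero. Thus $\rk\eta_+=1$ and $\rk\eta_-\le1$. Since $\str\eta=0$, we get $\dim\eta Q^0=1+\rk\eta_-$. But $\eta Q^0$ is a rational Hodge structure of odd weight, so its dimension is even. Hence $\eta Q$ has dimensions $1,2,1$.
\end{proof}

\section{Algebraization: proof of Theorem \ref{main}}\label{sec_main}
We continue to assume \DC, and we leave abelian varieties until last.

\begin{proof}[Proof of {\rm(ii)}]
By Theorem \ref{splitting}, write $H^*(X)=N_{\rm I}\oplus N_{\rm II}$, collecting the summands of each type. Every algebraic class in $N_{\rm II}$ is numerically trivial, and no nonzero one in $N_{\rm I}$ is. So cycles modulo numerical equivalence are identified with $A^*(X)\cap N_{\rm I}$, compatibly with $L$ and with the intersection pairing. The inverse Lefschetz isomorphisms are algebraic on $N_{\rm I}$. This gives hard Lefschetz, and the Hodge--Riemann relations are inherited from cohomology.

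Let $\mathcal M$ be the full subcategory of homological motives formed by the direct summands of finite sums of Tate twists of summands of type I. Each Lefschetz summand is self-dual up to a twist. A tensor product of two summands of type I is a Lefschetz summand lying in degrees of a single parity. It therefore has no summand of type II, since the projector of such a summand has supertrace zero. Hence $\mathcal M$ is a rigid tensor subcategory without nonzero numerically trivial morphisms.

The functor from $\mathcal M$ to numerical motives is thus fully faithful. It sends $N_{\rm I}$ to the motive of $X$, so it is an equivalence. Numerical motives form a semisimple abelian category \cite{Jannsen}. Objects of $\mathcal M$ have algebraic K\"unneth projectors, which provide the weight grading, and Betti cohomology on $\mathcal M$ provides the fibre functor.
\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
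The first assertion is Proposition \ref{elliptic} for $N=H^*(X)$. If the Lefschetz standard conjecture fails for $X$, then there is a summand $N=eH^*(X)$ of type II, say of width $w$. The class $eL^w\in(N\otimes N)^{2w}$ is nonzero and numerically trivial. By Proposition \ref{elliptic},
\[(N\otimes N)^{2w-1}=(N^w\otimes N^{w-1})\oplus(N^{w-1}\otimes N^w)\]
is exceptional. A two-dimensional Hodge structure of odd weight is irreducible, so $N^w\otimes N^{w-1}$ is exceptional. By hard Lefschetz it is isomorphic to $N^{-w}\otimes N^{1-w}\subseteq H^{d-w}_{\rm prim}(X)\otimes H^{d-w+1}_{\rm prim}(X)$.
\end{proof}

To move cycles between fibres we use a variant of the argument of \cite{Abdulali,Andre}. It is unconditional.

\begin{lemma}\label{transport}
In the situation of Theorem \ref{main}{\rm(iv)}, suppose that homological and numerical equivalence agree in dimension $p$ on $\overline\cX$ and in codimension $p$ on $X_0$. Then a flat class $(z_s)_{s\in S}$ of degree $2p$ with $z_0$ algebraic is the restriction of an algebraic class on $\overline\cX$.
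\end{lemma}
\begin{proof}
By the theorem of the fixed part \cite[4.1.1]{DeligneHodge}, $(z_s)$ is the restriction of some $\tilde z\in H^{2p}(\overline\cX)$. By the first hypothesis there is $\gamma\in A^p(\overline\cX)$ having the same intersection numbers as $\tilde z$ with all $p$-cycles. The algebraic class $\gamma|_{X_0}-z_0$ is then numerically trivial, so it vanishes. By flatness, $\gamma|_{X_s}=z_s$ for all $s$.
\end{proof}

\begin{proof}[Proof of {\rm(iv)}]
Combine Lemma \ref{transport} with (iii). For $q=\dim\overline\cX-p$, the Hodge structure $H^{2q-1}(\overline\cX)$ is isomorphic to $H^{2p+1}(\overline\cX)$ by hard Lefschetz.
\end{proof}

For (i) we connect two given abelian varieties by a family over a projective surface which has no first cohomology, even with local coefficients. The passage to a totally real field is borrowed from Andr\'e \cite[\S6.3]{Andre}, who used a quadratic field to obtain families over complete curves. We also need a theorem of Margulis \cite[Ch.~IX, \S\S5--6]{Margulis}: if $\Gamma$ is an irreducible lattice in a connected semisimple Lie group with finite centre, no compact factors, and real rank at least two, then $H^1(\Gamma,E)=0$ for every finite-dimensional real representation $E$ of $\Gamma$.

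\begin{proof}[Proof of {\rm(i)}]
Consider a polarized abelian scheme over a smooth, connected base, with a flat class $z$ of degree $2p$ which is algebraic on a fibre $A_0$. We show that $z$ is algebraic on any other fibre $A_1$.

Identify the first homology groups of the fibres along a path with a symplectic space $V$, so that $z\in\bigwedge^{2p}V^\vee$. Let $G$ be the identity component of the stabilizer of $z$ in $\mathrm{Sp}(V)$. By the theorem of the fixed part, $z$ is a Hodge class on every fibre. So the complex structures of the fibres give a continuous family of homomorphisms $U(1)\to G(\R)$. Conjugation by such a complex structure is a Cartan involution of $G$, so $G$ is reductive. All these homomorphisms lie in a single $G(\R)^+$-conjugacy class $D$, which is a Hermitian symmetric subdomain of Siegel space. Let $x_0,x_1\in D$ correspond to $A_0,A_1$. If $D$ is a point there is nothing to prove. Otherwise $D=\prod_iD_i$, the product running over the $\Q$-almost simple factors $G_i$ of $G$ with $G_i(\R)$ non-compact.

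Choose a totally real field $F$ of prime degree $n>\dim G$; in particular $n\ge3$. It is linearly disjoint from the fields of definition of the absolutely simple factors of $G$, so $G_i'=\mathrm{Res}_{F/\Q}(G_i)_F$ is $\Q$-almost simple. Let $\Gamma_i\subseteq G'_i(\Q)\cap G'_i(\R)^+$ be a torsion-free arithmetic subgroup which preserves the lattice $V_{\mathbb Z}\otimes\mathcal O_F$ and acts trivially on it modulo $3$. Put $\Gamma=\prod_i\Gamma_i$. Each $\Gamma_i$ is an irreducible lattice in the product of the non-compact factors of $G_i'(\R)^+$, a group of real rank at least $n$. By Margulis' theorem and the Hochschild--Serre spectral sequence, $H^1(\Gamma,E)=0$ for all finite-dimensional $E$.

Since $(V\otimes F)_\R=V_\R^n$, the quotient $\Gamma\backslash D^n$ carries a polarized family of abelian varieties with first homology $V\otimes F$. A proper $\Q$-parabolic subgroup of $G_i'$ is proper in each of the $n$ factors $G_i(\R)$ of $G_i'(\R)$. So the boundary of the Baily--Borel compactification \cite{BB} of $\Gamma\backslash D^n$ has codimension at least $n\ge3$. Hence there is a smooth complete intersection surface $S$ which avoids the boundary and passes through the images of the diagonal points $(x_0,\dots,x_0)$ and $(x_1,\dots,x_1)$. It is isotopic to a general complete intersection, so $\pi_1(S)=\Gamma$ by the Lefschetz theorem for quasi-projective varieties \cite[II.1.2]{GM}. Let $\varphi:\cX\to S$ be the resulting abelian scheme. Its fibres over the two points are $A_0^n$ and $A_1^n$.

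We have $H^1(S,R^j\varphi_*\Q)=0$ for all $j$, and $H^3(S,R^j\varphi_*\Q)=0$ by duality. The involution $[-1]^*$ acts on $H^i(S,R^j\varphi_*\Q)$ by $(-1)^j$, and only even $i$ occur. It therefore acts on $H^r(\cX)$ by $(-1)^r$. For a numerically trivial projector $e$ on $H^*(\cX)$ it follows that
\[\rk e=\str([-1]^*e)=0.\]
So $H^*(\cX)$ has no summand of type II, and by Theorem \ref{splitting} homological and numerical equivalence agree on $\cX$. The same argument applies to the fibres of $\varphi$. Thus Lemma \ref{transport} applies to $\varphi$.

Extend $z$ to an $F$-multilinear form on $V\otimes F$, and let $z'$ be its trace to $\Q$. This is a $\Gamma$-invariant alternating form, hence a flat class for $\varphi$. Over $\R$ it equals $\sum_\tau(1\otimes\tau)^*z$, summed over the embeddings $\tau:F\to\R$. The map $\tau\mapsto(1\otimes\tau)^*z$ is polynomial on $\mathrm{Hom}_\Q(F,\R)$. At rational points its values are algebraic on $A_0^n$, being multiples of pullbacks of $z$ along homomorphisms $A_0^n\to A_0$. So all its values lie in $A^p(A_0^n)\otimes\R$, and the rational class $z'$ is algebraic on $A_0^n$.

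By Lemma \ref{transport}, $z'$ is algebraic on $A_1^n$. Its pullback along the homomorphism $A_1\to A_1^n$ given by $v\mapsto v\otimes1$ is $nz$. Hence $z$ is algebraic on $A_1$.

This proves the variational Hodge conjecture for abelian schemes. By the work of Deligne and Andr\'e, every Hodge class on an abelian variety is obtained from algebraic classes by sums, pullbacks, and flat transport in abelian schemes; see \cite[\S6]{Andre} or \cite[Thm.~3 and the remarks after it]{MilneAV}. The Hodge conjecture for abelian varieties follows.
\end{proof}

Two remarks are in order. The first is unconditional. The class $\xi$ in the proof of Theorem \ref{lefschetz} has Chern character in $F^p_{\rm flat}$, yet by Lemmas \ref{ambient} and \ref{nonambient} it does not itself lift to $(\varprojlim_rK_0(Y_r))_\Q$. So the stronger conclusion of \cite[Thm.~1.1]{Morrow}, that the given class lifts, is false over $\CC[[t]]$, as was suspected in \cite[Rem.~1.3]{BEK}. The cycles in Theorem \ref{main} all come from the homologically trivial correction which \DC\ must then supply.

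The second concerns what remains open. The standard conjectures imply the variational Hodge conjecture \cite{Andre}, and hence \DC. We have not proved the full converse. By Proposition \ref{elliptic}, the standard conjectures over $\CC$ are equivalent to \DC\ together with one further statement: no homological motive with Betti numbers $1,2,1$ in three consecutive degrees is numerically zero. We do not know how to exclude such a motive, and this is the only reason for the exceptions in Theorem \ref{main}(iii) and (iv).

\end{document}
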